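# Nonlocal minimal surfaces in three-dimensional contact manifolds have no singular points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a three-dimensional contact sub-Riemannian manifold and let $s\in(0,1)$. We prove that the boundary of a minimizer of the $s$-perimeter is an embedded $C^{1,\gamma}$ surface, in the usual sense, for every $\gamma<s/2$. There is no exceptional set: the conclusion holds at characteristic points too. The corresponding statement for the classical sub-Riemannian perimeter is false. We also show that entire minimizers in the Heisenberg group are vertical half-spaces or are bounded by entire graphs.

## 1. Introduction

The regularity theory for minimizers of the fractional perimeter in $\mathbf R^n$ began with Caffarelli, Roquejoffre and Savin [CRS]. They proved that flat boundaries are $C^{1,\alpha}$, and that the singular set has dimension at most $n-2$. Savin and Valdinoci [SV] then excluded singular points in the plane. Flatness theorems have recently been obtained for almost minimizers [DSVV] and for stationary sets [WW].

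On a Riemannian manifold, Caselli, Florit-Simon and Serra [CFS] defined the fractional perimeter through the heat kernel, and Moy [Moy] proved the flatness theorem. Moy's idea is to freeze the metric at a point. By Duhamel's formula, the true kernel differs from the frozen one by an integrable error, and the frozen kernel has the point symmetry on which the Euclidean proof rests.

We use this idea to decide whether nonlocal minimal surfaces in a three-dimensional contact manifold can have singularities. For the classical perimeter they can: in the Heisenberg group $\mathbb H$ there are entire area-minimizing graphs that are Lipschitz but not $C^1$ [Rit]. The Bernstein theorems of [CHMY, RR] start from a $C^2$ surface. Fractional perimeters in Carnot groups were studied in [FMPPS], and vertical half-spaces were shown to be minimizers in [CDPP]. The regularity results that we know in the literature for this setting are the density and porosity estimates of Kline [Kli], which hold in metric spaces.

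### 1.1. Fractional perimeter in a contact manifold

Let $M$ be a smooth $3$-manifold with a contact distribution $\mathcal D$, a smooth metric on $\mathcal D$, and a smooth positive measure $\mu$. We do not assume completeness. Let $\Delta=\operatorname{div}_\mu\nabla_H$ be the sub-Laplacian, with its Friedrichs extension, and let $H(t,p,q)$ be its heat kernel. Fix $s\in(0,1)$ and set
$$K_M(p,q)=\int_0^\infty H(t,p,q)\frac{dt}{t^{1+s/2}},\qquad \operatorname{Per}_s(E;\Omega)=\iint_{M^2\setminus(\Omega^c)^2}|\chi_E(p)-\chi_E(q)|\,K_M\,d\mu\,d\mu .$$

**Definition 1.1.** A measurable set $E$ is a *minimizer* in an open set $\Omega$ if, for every open $\Omega'\Subset\Omega$, the quantity $\operatorname{Per}_s(E;\Omega')$ is finite and is at most $\operatorname{Per}_s(F;\Omega')$ whenever $F\triangle E\subset\Omega'$. A minimizer in the whole space is called *entire*.

The interior of $E$ consists of the points near which $E$ has full measure, and the exterior of those near which it is null. The remaining points form $\partial E$. We choose the representative of $E$ that contains its interior and misses its exterior.

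The model space is $\mathbb H=\mathbf R^3$, with points $p=(p',p_3)$, product
$$pq=p+q+\tfrac12(p_1q_2-p_2q_1)e_3,$$
Lebesgue measure, and orthonormal frame $Z_1=\partial_1-\frac12p_2\partial_3$, $Z_2=\partial_2+\frac12p_1\partial_3$. A *vertical half-space* is a set $\{\nu\cdot p'<c\}$ with $\nu\in\mathbf R^2\setminus\{0\}$.

### 1.2. Main results

**Theorem 1.2.** *Let $E$ be a minimizer in $\Omega\subset M$. Then $\partial E\cap\Omega$ is an embedded surface of class $C^{1,\gamma}$ for every $\gamma<s/2$.*

Regularity is meant with respect to the smooth structure of $M$. In particular the theorem covers the *characteristic points*, where the tangent plane is $\mathcal D_p$.

**Theorem 1.3.** *Let $E$ be an entire minimizer in $\mathbb H$ with $\partial E\neq\emptyset$. Then either $E$ is a vertical half-space, or one of $E$, $E^c$ equals $\{p_3<u(p')\}$ up to a null set, where $u\in C^{1,\gamma}_{\rm loc}(\mathbf R^2)$ for all $\gamma<s/2$ and $|u(p')|\le C(1+|p'|^2)$.*

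*Remark 1.4.* Both alternatives occur, and so do characteristic points. Let $\varphi$ be $p_1$, $p_3$ or $p_3-\frac12p_1p_2$. Every $p$ is fixed by an isometry that changes the sign of $\varphi-\varphi(p)$, obtained by conjugating $(q_1,q_2,q_3)\mapsto(-q_1,q_2,-q_3)$ by translations and rotations. Hence $\int\operatorname{sign}(\varphi(q)-\varphi(p))H(t,p,q)\,dq=0$. The inequality
$$|\chi_F(p)-\chi_F(q)|\ge(\chi_F(p)-\chi_F(q))\operatorname{sign}(\varphi(q)-\varphi(p))$$
is an equality for $F=\{\varphi<0\}$, so this set is a minimizer by calibration, as in [Cab]. The third example has a line of characteristic points.

*Remark 1.5.* The linearization of the classical equation at $\{p_1=0\}$ is $\partial_2^2$, which does not regularize in $p_3$. The nonlocal linearization has jumps in all directions of the plane. This explains why Theorem 1.2 has no classical counterpart. We do not claim that the exponent $s/2$ is optimal.

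### 1.3. Notations

In $\mathbb H$ we have $p^{-1}=-p$. We use the dilations $\delta_rp=(rp',r^2p_3)$, the norm $\|p\|=(|p'|^4+16p_3^2)^{1/4}$, the distance $d(p,q)=\|p^{-1}q\|$ and its balls $B_r(p)$, with $B_r=B_r(0)$. Rotations of $p'$ are automorphisms preserving the norm. We put $Z_3=\partial_3$, and $[b]=b_1+b_2+2b_3$ for a multi-index $b$. If $\nabla_H\varphi=(Z_1\varphi,Z_2\varphi)$ is Lipschitz for $d$, integration along a horizontal curve gives
$$\varphi(pz)=\varphi(p)+\nabla_H\varphi(p)\cdot z'+O(\|z\|^2).\tag{1.1}$$

We write $\tilde\chi_E=\chi_E-\chi_{E^c}$ and $E^{p,r}=\delta_{1/r}(p^{-1}E)$. We say that $E$ *agrees with $\{P<0\}$ up to $e$ in $U$* if $U\cap\{P<-e\}\subset E$ and $U\cap\{P>e\}\subset E^c$.

We fix a smooth function $\eta$ of $\|z\|$, with values in $[0,1]$, equal to $1$ on $B_{1/2}$ and supported in $B_1$. We set $\eta_\ell=\eta\circ\delta_{1/\ell}$. Throughout, $0<\alpha<s$ and $\gamma=\alpha/2$.

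### 1.4. Organization of the paper

In Section 2 we freeze the metric and reduce the problem to $\mathbb H$. We iterate Moy's Duhamel step in order to control derivatives of the error. This iteration is Levi's parametrix method, used on CR manifolds in [BGS].

Section 3 contains density estimates and compactness, following [CRS], and the Euler–Lagrange inequality, following [Cab].

In Section 4 we prove an improvement of flatness theorem with exponent $2+\alpha$. The scheme is that of [CRS, Moy], but these papers stop below the exponent $1+s$, where the tails diverge. We control only the oscillation of the tails, in the spirit of [Ser]. Since $p_3$ has weight two, an exponent above $2$ is what produces a Euclidean tangent plane.

In Section 5 we study entire minimizers. We adapt the comparison with translates of [SV, CSV] to contact flows, and send graphs to infinity as in [FV]. Euclidean relatives of two further steps are the half-space theorem of [CT] and the gradient estimate of [CC].

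In Section 6 we treat the scales at which a minimizer is not flat, and prove the two theorems.

## 2. Heat kernel estimates

### 2.1. Freezing the metric

A *model kernel* is a smooth positive function $K$ on $\mathbb H\setminus\{0\}$ with $K(-z)=K(z)$ and $K(\delta_rz)=r^{-4-s}K(z)$. We identify it with the symmetric kernel $K(p^{-1}q)$.

By Darboux's theorem, each point of $M$ has a chart onto a neighborhood of $0\in\mathbb H$ in which $\mathcal D$ is spanned by $Z_1,Z_2$. In this chart $\mu=\varpi\,dp$ and $\Delta=\sum g^{ij}Z_iZ_j+\sum b^iZ_i$.

The frozen operator $\Delta^p=\sum g^{ij}(p)Z_iZ_j$ is conjugate to $Z_1^2+Z_2^2$ by an automorphism $(z',z_3)\mapsto(Az',(\det A)z_3)$ depending smoothly on $p$. Its heat kernel is therefore $h_t^p(z)=t^{-2}h_1^p(\delta_{1/\sqrt t}z)$, where $h_1^p$ is a positive even Schwartz function [FS, VSC] depending smoothly on $p$. Hence
$$K_p:=\varpi(p)\int_0^\infty h_t^p\,\frac{dt}{t^{1+s/2}}$$
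is a model kernel.

**Proposition 2.1.** *Set $k_M(p,z)=K_M(p,pz)\varpi(p)\varpi(pz)$. For $p,z$ near $0$, $|a|\le2$ and $|b|\le1$,*
$$\big|\partial_p^a\partial_z^b\big(k_M(p,z)-K_p(z)\big)\big|\le C\|z\|^{-3-s-[b]}.$$
*If $V\Subset V'$ are small neighborhoods of $0$, then $p\mapsto\int_{M\setminus V'}\tilde\chi_E(q)K_M(p,q)\,d\mu(q)$ is bounded and Lipschitz on $V$.*

*Proof.* Say that a function has *weight $j$* if it has the form $t^{(j-4)/2}v(p;\delta_{1/\sqrt t}z)$, with $v$ smooth in $p$ with values in the Schwartz class. Multiplication by $z^b$ raises the weight by $[b]$, and $Z_1,Z_2$ lower it by one.

*Step 1. The parametrix.* If $G$ has weight $j-2$ with $j\ge1$, then
$$v_t=\int_0^tG_\tau*h^p_{t-\tau}\,d\tau$$
solves $(\partial_t-\Delta^p)v=G$ and has weight $j$. Indeed, the integral converges because $\|G_\tau\|_{L^1}=C\tau^{j/2-1}$, and it has the right homogeneity. To see that $v_1$ is Schwartz, put left-invariant derivatives on the second factor when $\tau<1/2$, and right-invariant derivatives on the first when $\tau>1/2$. Derivatives in $p$ preserve the weights.

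Start from $v^0=\varpi(p)^{-1}h^p$, and expand $g^{ij}(pz)$ and $b^i(pz)$ by Taylor's formula in $z$. Using the previous paragraph inductively, we find $v^j$ of weight $j$ such that $(\partial_t-\Delta)(v^0+\dots+v^J)$ is a finite sum of smooth functions of $(p,z)$ times functions of weight at least $J-1$. Let
$$w_t(p,q)=\beta(t)\,\eta_\ell(z)\sum_{j\le J}v_t^j(p;z),\qquad z=p^{-1}q,$$
where $\ell$ is small and $\beta$ is a cutoff equal to $1$ near $0$ and vanishing for $t\ge1$. Then $G_t=(\partial_t-\Delta_q)w_t$ is compactly supported in $q$ and vanishes for $t\ge1$. Any prescribed number of its derivatives in $(p,q)$ are bounded uniformly in $t$, if $J$ is large.

*Step 2. The remainder.* We have $w_t(p,\cdot)\mu\to\delta_p$ as $t\to0$, with bounded mass. Apply Duhamel's formula on $(\varepsilon,t)$ and let $\varepsilon\to0$. This gives
$$R_t(p,\cdot):=H(t,p,\cdot)-w_t(p,\cdot)=-\int_0^te^{(t-\tau)\Delta}G_\tau(p,\cdot)\,d\tau .$$
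The semigroup commutes with $\partial_p$ and $\Delta_q$, and is a contraction of $L^1$ and $L^2$. So, for any given $a$ and $l$, both norms of $\Delta_q^l\partial_p^aR_t$ are at most $C\min(t,1)$ when $J$ is large. Hörmander's subelliptic estimate [Hör] bounds a local $C^m$ norm by the local $L^2$ norms of finitely many powers of $\Delta$. Thus $R_t=O(\min(t,1))$ locally in $C^3$.

*Step 3. Integration against $t^{-1-s/2}dt$.* The remainder contributes a $C^3$ function. Near $z=0$, the term $v^0$ contributes $\varpi(p)^{-2}K_p$ plus a smooth function. The derivative $\partial_p^a\partial_z^b$ of the contribution of $v^j$, $j\ge1$, is bounded by
$$C\int_0^\infty t^{-(3+[b]+s)/2}\big(1+\|z\|/\sqrt t\big)^{-10}\frac{dt}t=C\|z\|^{-3-s-[b]}.$$
Multiplying by $\varpi(p)\varpi(pz)$ gives the first claim. The second follows from the $L^1$ bounds on $R_t$ and $\partial_pR_t$, because $w_t$ and $\partial_pw_t$ are $O(t)$ away from the diagonal. ∎

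### 2.2. Reduction to the Heisenberg group

**Definition 2.2.** Let $N$ be a symmetric kernel on $\mathbb H$, and write $k(p,z)=N(p,pz)$. A pair $(N,f)$ is *admissible*, with constant $\Lambda$, if:

1. $k\ge\Lambda^{-1}\|z\|^{-4-s}$, and $|Z^a_p\partial_z^bk|\le\Lambda\|z\|^{-4-s-[b]}$ for $|b|\le1$ and all words $Z^a$ of length at most $2$ in $Z_1,Z_2,Z_3$;
2. $|k(p,z)-K_p(z)|\le\Lambda\|z\|^{-3-s}$ for some model kernels $K_p$ depending continuously on $p$;
3. $|f|\le\Lambda$, and $f$ is $\Lambda$-Lipschitz for $d$.

Define $\operatorname{Per}_N$ like $\operatorname{Per}_s$, with kernel $N$ and Lebesgue measure. A *minimizer for $(N,f)$* is a minimizer of $\operatorname{Per}_N(E;\Omega')+2\int_{E\cap\Omega'}f$ in the sense of Definition 1.1. Its complement is a minimizer for $(N,-f)$.

If $E$ is a minimizer for $(N,f)$, then $E^{p,r}$ is one for
$$N^{p,r}(x,y)=r^{4+s}N(p\delta_rx,p\delta_ry),\qquad f^{p,r}=r^sf(p\delta_r\,\cdot).$$
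For $r\le1$ this pair is admissible with the same constant. If $p_j\to p$ and $r_j\to0$, then $N^{p_j,r_j}\to K_p$ locally uniformly off the diagonal. A pair $(K,0)$, with $K$ a model kernel, is invariant under all these changes, for every $r>0$.

**Proposition 2.3.** *Let $E$ be a minimizer near a point of $M$. In a suitably dilated Darboux chart at this point, $E$ coincides in $B_2$ with a minimizer in $B_2$ for an admissible pair.*

*Proof.* Let $\zeta$ be a cutoff with small support, equal to $1$ on a neighborhood $V'$ of $0$. Set
$$N(p,q)=\zeta(p)\zeta(q)K_M(p,q)\varpi(p)\varpi(q)+(1-\zeta(p)\zeta(q))K_0(p^{-1}q).$$
By Proposition 2.1, conditions 1 and 2 hold, with model kernels $\zeta(p)^2K_p+(1-\zeta(p)^2)K_0$.

Let $E^\flat\subset\mathbb H$ be the part of $E$ in the chart. If $F\triangle E\subset V\Subset V'$, the interactions inside $V'$ are the same for both kernels, and those between $V$ and the complement of $V'$ are affine in $\chi_F$. Hence
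$$\operatorname{Per}_s(F;V)-\operatorname{Per}_s(E;V)=\operatorname{Per}_N(F^\flat;V)-\operatorname{Per}_N(E^\flat;V)+2\int(\chi_F-\chi_E)f,$$
where
$$f(p)=\int_{\mathbb H\setminus V'}\tilde\chi_{E^\flat}N(p,q)\,dq-\varpi(p)\int_{M\setminus V'}\tilde\chi_EK_M(p,q)\,d\mu(q).$$
This function is Lipschitz on $V$ by Proposition 2.1. Extend it to $\mathbb H$ and dilate. ∎

## 3. Minimizers and nonlocal mean curvature

### 3.1. Density estimates and compactness

Write $I(A,B)=\int_A\int_BN$. By the triangle inequality,
$$I(A,B_\rho^c)\le C\int_A(\rho-\|q\|)^{-s}dq\quad\text{for }A\subset B_\rho .$$
In particular $I(B_\rho,B_\rho^c)\le C\rho^{4-s}$. Comparing a minimizer $E$ with $E\setminus B_\rho$, we get
$$\operatorname{Per}_N(E;B_\rho)\le C\rho^{4-s}+2\rho^4|B_1|\,\|f\|_\infty .\tag{3.1}$$

**Lemma 3.1.** *There is $c=c(\Lambda,s)>0$ such that, if $E$ is a minimizer in $B_r(p)$ with $r\le1$ and $|E\cap B_r(p)|\le cr^4$, then $|E\cap B_{r/2}(p)|=0$. The same holds for $E^c$.*

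*Proof.* Take $p=0$, $r=1$, and $A=E\cap B_\rho$ with $\rho<1$. Comparison with $E\setminus A$ gives $I(A,A^c)\le2I(A,B_\rho^c)+\Lambda|A|$. Around any point, the ball of volume $2|A|$ meets $A^c$ in measure at least $|A|$. So $I(A,A^c)\ge c|A|^{1-s/4}$.

Let $\rho_j=\frac12+2^{-j-1}$ and $v_j=|E\cap B_{\rho_j}|$. Integrating in $\rho\in(\rho_{j+1},\rho_j)$ yields $v_{j+1}^{1-s/4}\le C2^jv_j$. Hence $v_j\to0$ if $v_0$ is small. ∎

By Lebesgue's differentiation theorem, the boundary of a minimizer is null. Lemma 3.1 also has the following consequence.

**(U)** If minimizers $E_j$, with a common constant $\Lambda$, converge in $L^1_{\rm loc}$ to $F$, then every compact subset of the interior (resp. exterior) of $F$ eventually lies in the interior (resp. exterior) of $E_j$. In particular, limits of points of $\partial E_j$ belong to $\partial F$.

**Lemma 3.2.** *Let $E_j$ be minimizers in $B_{R_j}$, $R_j\to\infty$, for admissible pairs $(N_j,f_j)$ with a common constant. Assume that $\|f_j\|_\infty\to0$ and that $N_j$ converges pointwise to a model kernel $K$. Then a subsequence converges in $L^1_{\rm loc}$ to an entire minimizer for $(K,0)$.*

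*Proof.* By (3.1), the functions $\chi_{E_j}$ are locally within $C\varepsilon^s$ in $L^1$ of their group mollifications at scale $\varepsilon$. So a subsequence converges to some $\chi_E$. If $F\triangle E\subset B_R$, compare $E_j$ with $(F\cap B_R)\cup(E_j\setminus B_R)$:
$$\operatorname{Per}_{N_j}(E_j;B_R)\le\operatorname{Per}_{N_j}(F;B_R)+2I_j\big(B_R,(E_j\triangle E)\setminus B_R\big)+o(1).$$
Since $N_j\le CK$, we conclude by Fatou's lemma on the left and dominated convergence on the right. ∎

### 3.2. The Euler–Lagrange inequality

Let $k^{\rm ev}$ and $k^{\rm od}$ be the even and odd parts of $k$ in $z$. The symmetry of $N$ reads $k(p,-z)=k(pz^{-1},z)$. With $Y=z_1\partial_{z_2}-z_2\partial_{z_1}$, condition 1 therefore gives
$$|k^{\rm od}|+|\partial_pk^{\rm od}|+|Yk^{\rm od}|\le C\|z\|^{-3-s}\tag{3.2}$$
for $\|z\|\le1$ and bounded $p$.

We say that $E$ has an *interior tangent paraboloid* at $p$ if, for some unit vector $\nu$ and some $A$, we have $pz\in E$ for all small $z$ with $\nu\cdot z'<-A\|z\|^2$. Exterior paraboloids are defined through $E^c$. The *nonlocal mean curvature* is
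$$\mathcal H_N[E](p)=\lim_{\varepsilon\to0}\int_{\|z\|>\varepsilon}\tilde\chi_E(pz)k(p,z)\,dz .$$
On a symmetric domain the integrand may be replaced by $S\,k^{\rm ev}+\tilde\chi_E(p\,\cdot)k^{\rm od}$, where $S$ is the even part of $\tilde\chi_E(p\,\cdot)$. With an interior paraboloid, $S\ge0$ near $0$ outside $\{|\nu\cdot z'|\le A\|z\|^2\}$, and this set meets $B_\ell$ in measure $O(\ell^5)$. Hence, for small $\ell$,
$$\int_{\varepsilon<\|z\|<\ell}\tilde\chi_E(pz)k(p,z)\,dz\ge-C\ell^{1-s},\tag{3.3}$$
and $\mathcal H_N[E](p)$ exists in $(-\infty,+\infty]$.

**Lemma 3.3.** *If a minimizer for $(N,f)$ has an interior tangent paraboloid at $p\in\partial E$, then $\mathcal H_N[E](p)\le f(p)$. With an exterior one, $\mathcal H_N[E](p)\ge f(p)$.*

The proof uses only that $f$ is continuous and that $N\ge0$ is symmetric, with $k+|\partial_pk|\le C\|z\|^{-4-s}$ for $p$ in bounded sets.

*Proof.* Take $p=0$ and $\varphi(q)=\nu\cdot q'+(A+1)\|q\|^2$. Its horizontal gradient is Lipschitz for $d$ and does not vanish on a small ball $U$, and $\varphi\ge\|q\|^2$ on $U\setminus E$. The sets $D=(U\setminus E)\cap\{\varphi<\tau\}$ have positive measure and shrink to $0$ as $\tau\downarrow0$.

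For $q\in D$ put $E_q=E\cup(U\cap\{\varphi<\varphi(q)\})$. By (1.1), $E_q$ satisfies (3.3) at $q$, with uniform constants. The function $\tilde\chi_{E_q}$ equals $\tilde\chi_E$ outside $D$, and equals $\operatorname{sign}(\varphi(q)-\varphi)$ almost everywhere on $D$. The latter is antisymmetric, so its integral over $D\times D$ against a symmetrically truncated kernel vanishes. Fatou's lemma, and then comparison of $E$ with $E\cup D$, give
$$\int_D\mathcal H_N[E_q](q)\,dq\le I(D,E)-I(D,E^c\setminus D)\le\int_Df .$$
So there are points $q\to0$ with $\mathcal H_N[E_q](q)\le f(q)$. Use (3.3) on $\{\|z\|<\ell\}$ and pass to the limit on the rest. We obtain
$$\int_{\|z\|>\ell}\tilde\chi_E(z)k(0,z)\,dz\le f(0)+C\ell^{1-s}.$$
Let $\ell\to0$. The second statement follows by passing to the complement. ∎

### 3.3. Smooth level sets

For a smooth function $\varphi$ with $\nabla_H\varphi(p)\neq0$, set
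$$\mathfrak h_\ell[\varphi](p)=\mathrm{p.v.}\int\operatorname{sign}\big(\varphi(p)-\varphi(pz)\big)\,\eta_\ell(z)k(p,z)\,dz .$$

**Lemma 3.4.** *Given $A$, there are $\ell_0$ and $C$, depending on $A,\Lambda,s$, with the following property. On the set where $\|p\|<A$, $\|\varphi\|_{C^3(B_{A+1})}<A$ and $|\nabla_H\varphi(p)|>1/A$, the map $(\varphi,p)\mapsto\mathfrak h_\ell[\varphi](p)$ is locally Lipschitz with constant $C\ell^{1-s}$, for all $\ell\le\ell_0$.*

*Proof.* Let $(\varphi_\theta,p_\theta)$ be a segment of unit speed in this set. Let $\mathcal R_\theta$ be the rotation taking $e_1$ to the direction of $\nabla_H\varphi_\theta(p_\theta)$, and write $z=(z_1,w)$. Near $0$, the set $\{\varphi_\theta(p_\theta\mathcal R_\theta z)<\varphi_\theta(p_\theta)\}$ is a subgraph $\{z_1<g_\theta(w)\}$. For every $\theta$, both $g_\theta$ and its derivative in $z_2$ vanish at $0$. Thus $|g_\theta|+|\partial_\theta g_\theta|\le C\|w\|^2$, where $\|w\|=\|(0,w)\|$.

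With $\kappa_\theta(z)=\eta_\ell(z)k(p_\theta,\mathcal R_\theta z)$, we have
$$\mathfrak h_\ell[\varphi_\theta](p_\theta)=-\int\operatorname{sign}(z_1)\,\kappa_\theta^{\rm od}\,dz+2\int_{\mathbf R^2}\int_0^{g_\theta(w)}\kappa_\theta(z_1,w)\,dz_1\,dw .$$
Condition 1 gives $|\kappa_\theta|+|\partial_\theta\kappa_\theta|\le C\|z\|^{-4-s}$, and (3.2) gives $|\partial_\theta\kappa_\theta^{\rm od}|\le C\|z\|^{-3-s}$. The derivative in $\theta$ is therefore at most
$$C\int_{B_\ell}\|z\|^{-3-s}dz+C\int_{\|w\|<\ell}\|w\|^{-2-s}dw\le C\ell^{1-s}.\qquad∎$$

## 4. Improvement of flatness to second order

Let $\mathcal P$ be the set of polynomials
$$P(z)=\nu\cdot z'+Q(z')+\lambda z_3,\qquad \tfrac12\le|\nu|\le2,\quad |Q|+|\lambda|\le1,$$
where $Q$ is a quadratic form. We say that $E$ is *$\sigma$-flat at $(p,r)$* if $E^{p,r}$ agrees with $\{\nu\cdot z'<0\}$ up to $\sigma$ in $B_1$, for some unit vector $\nu$.

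**Theorem 4.1.** *There are $\sigma,C>0$, depending on $N,\Lambda,s,\alpha$, such that the following holds. Let $(N,f)$ be admissible, $p\in\overline{B_1}$ and $r\le1$. Let $E$ be a minimizer in $B_r(p)$ with $p\in\partial E$. If $E$ is $\sigma$-flat at $(p,r)$, then for some $P\in\mathcal P$ the set $E^{p,r}$ agrees with $\{P<0\}$ up to $C\|z\|^{2+\alpha}$ in $B_1$.*

For a pair $(K,0)$ with $K$ a model kernel, the theorem holds for all $p$ and $r$, by invariance. It follows from a one-step statement, in which $\rho_j=2^{-j}$.

**Proposition 4.2.** *There is $k_0$ with the following property. Let $E,p,r$ be as above, without the flatness assumption, and let $k\ge k_0$. Suppose that $P_0,\dots,P_k\in\mathcal P$ satisfy*

- *$E^{p,r}$ agrees with $\{P_j<0\}$ up to $\rho_j^{2+\alpha}$ in $B_{\rho_j}$, for $j\le k$;*
- *$|P_j-P_{j-1}|\le\rho_{j-1}^{2+\alpha}$ in $B_{\rho_{j-1}}$, for $1\le j\le k$.*

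*Then both properties hold for $j=k+1$, for some polynomial $P_{k+1}$ of weighted degree at most $2$ with $P_{k+1}(0)=0$.*

*Proposition 4.2 implies Theorem 4.1.* Take $\sigma=\rho_{k_0}^{2+\alpha}$ and $P_j=\nu\cdot z'$ for $j\le k_0$, and iterate. At step $j$, the coefficients of weight $1$ change by $O(\rho_j^{1+\alpha})$ and those of weight $2$ by $O(\rho_j^\alpha)$. So all $P_j$ stay in $\mathcal P$ if $k_0$ is large. They converge to some $P$ with $|P-P_j|\le C\rho_j^{2+\alpha}$ in $B_{\rho_j}$. ∎

To prove Proposition 4.2, suppose that it fails along a sequence $k\to\infty$. We drop the index $k$ where possible, and write $E,N,f$ for the objects rescaled by $(p,r)$. Set
$$P=P_k,\qquad\rho=\rho_k,\qquad a=\rho^{1+\alpha}.$$
After a rotation and along a subsequence, the linear part of $P$ is $m_kz_1$ with $m_k\to m\in[\frac12,2]$, and $\widetilde N:=N^{0,\rho}$ converges to a model kernel $K$.

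Summing the differences $P_j-P_{j-1}$, we find that
$$E\text{ agrees with }\{P<0\}\text{ up to }C\varrho^{2+\alpha}\text{ in }B_\varrho,\qquad\rho\le\varrho\le1.\tag{4.1}$$
Since $\partial_1P\ge1/4$ near $0$, it follows that
$$|(E\triangle\{P<0\})\cap B_\varrho|\le C\varrho^{5+\alpha},\qquad\rho\le\varrho\le1.\tag{4.2}$$

### 4.1. The tail is almost constant

Fix a small $\ell_0$ for which Lemma 3.4 applies to $\mathcal P$ near $0$. Split $N=N_1+N_2$, with $N_1(q,y)=\eta_{\ell_0}(q^{-1}y)N(q,y)$. Let $R_0\ge1$, and let $R$ be a power of $2$, large compared with $R_0$.

For $q\in B_{R_0\rho}$ put $\mathfrak s_q=\operatorname{sign}(P(q)-P)$. If $E$ has a tangent paraboloid at $q$ and $k$ is large, then
$$\mathcal H_N[E](q)-f(q)=\mathrm{p.v.}\!\int_{B_{R\rho}}(\tilde\chi_E-\mathfrak s_q)N(q,\cdot)+\int_{B_{R\rho}^c}(\mathfrak s_0-\mathfrak s_q)N_1(q,\cdot)+G(q),\tag{4.3}$$
where
$$G(q)=\mathfrak h_{\ell_0}[P](q)-f(q)+\int\tilde\chi_EN_2(q,\cdot)+\int_{B_{R\rho}^c}(\tilde\chi_E-\mathfrak s_0)N_1(q,\cdot).$$

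The first three terms of $G$ are uniformly Lipschitz for $d$, by Lemma 3.4 and admissibility. For the last one, condition 1 gives
$$|N_1(q,y)-N_1(0,y)|\le C\|q\|\,\|y\|^{-5-s}\qquad\text{for }y\notin B_{R\rho}.$$
Summing over dyadic annuli with (4.2), and using $\alpha<s$, we get
$$|G(q)-G(0)|\le CR_0\rho\,\big(1+(R\rho)^{\alpha-s}\big).$$
If $q\in\partial E$, then $|P(q)|\le C(R_0\rho)^{2+\alpha}$ by (4.1). The middle term of (4.3) is then at most $C(R_0\rho)^{2+\alpha}(R\rho)^{-1-s}$ in absolute value.

Now divide (4.3) by $\rho^{1+\alpha-s}$ and rescale. Put
$$F=\delta_{1/\rho}E,\qquad h=\rho^{-1}P\circ\delta_\rho,\qquad A_{k,R}=\rho^{s-1-\alpha}G(0).$$
By Lemma 3.3, if $F$ has an interior tangent paraboloid at $\xi\in\partial F\cap B_{R_0}$, then
$$\frac1a\,\mathrm{p.v.}\!\int_{B_R}\big(\tilde\chi_F-\operatorname{sign}(h(\xi)-h)\big)\widetilde N(\xi,\cdot)+A_{k,R}\le e(R)+o(1).\tag{4.4}$$
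Here $e(R)=C_{R_0}R^{\alpha-s}$, and $o(1)\to0$ as $k\to\infty$. With an exterior paraboloid, the left-hand side is at least $-e(R)-o(1)$. Along a subsequence, $A_{k,R}\to A_R\in[-\infty,\infty]$ for every $R$.

### 4.2. Passing to the limit

Since $h\to mz_1$ in $C^\infty_{\rm loc}$, the functions $h$ and $w=(z_2,z_3)$ are coordinates on any bounded set when $k$ is large. In these coordinates define
$$u_k^-(w)=\frac1a\inf\{h\in[-1,1]:(h,w)\notin F\},\qquad u_k^+(w)=\frac1a\sup\{h\in[-1,1]:(h,w)\in F\},$$
$$u_k(w)=\frac1{2a}\int_{-1}^1\tilde\chi_F(h,w)\,dh .$$
Then $u_k^-\le u_k\le u_k^+$, and all three are locally bounded by (4.1). Extract a last subsequence along which $u_k\rightharpoonup u$ weakly-$*$ in $L^\infty_{\rm loc}$. Set
$$u^-(w)=\liminf_{k\to\infty,\ \tilde w\to w}u_k^-(\tilde w),\qquad u^+(w)=\limsup_{k\to\infty,\ \tilde w\to w}u_k^+(\tilde w).$$
The function $u^-$ is lower semicontinuous, $u^+$ is upper semicontinuous, and $u^-\le u\le u^+$ almost everywhere. Moreover,
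$$|u^\pm|\le C(1+\|w\|)^{2+\alpha},\qquad|u^\pm|\le1\ \text{ on }\{\|w\|<1\},\qquad u^-(0)\le0\le u^+(0).\tag{4.5}$$

Let $\mathcal K(w)=\frac2mK(0,w)$ and $\mathcal K_\ell=(1-\eta_\ell(0,\cdot))\mathcal K$. Let $U$ and $U^\pm$ be the products of $u$ and $u^\pm$ with the indicator function of $\{\|w\|<R\}$.

**Lemma 4.3.** *If a smooth $\phi$ touches $u^-$ from below at $w_0$, with $\|w_0\|<R_0$, then for all small $\ell$,*
$$\int_{\mathbf R^2}\big(U(w_0+y)-u^-(w_0)\big)\mathcal K_\ell(y)\,dy+A_R\le e(R)+C_\phi\ell^{1-s},\tag{4.6}$$
*after increasing the constant in $e(R)$. The symmetric statement holds for $u^+$. In particular $A_R$ is finite.*

*Proof.* We may assume that the contact is strict. Let $\Phi=h-a\phi(w)$. Minimize $\Phi$ over the closure of $F^c$, in $[-1,1]$ times a small closed ball around $w_0$. Along a subsequence, the minimum points $\xi$ satisfy $\xi\to(0,w_0)$ and $h(\xi)/a\to u^-(w_0)$. They lie on $\partial F$, and $F$ contains $\{\Phi<\Phi(\xi)\}$ in a fixed neighborhood of $\xi$. By (1.1), inequality (4.4) applies at $\xi$.

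Split its integral with the cutoff $\eta_\ell(\xi^{-1}\cdot)$. By Lemma 3.4 for the kernel $\widetilde N$, the inner part is at least
$$a^{-1}\big(\mathfrak h_\ell[\Phi](\xi)-\mathfrak h_\ell[h](\xi)\big)\ge-C_\phi\ell^{1-s}.$$
In the outer part, the integrand is supported in $\{|h|\le Ca\}$, and
$$\frac1a\int_{-1}^1\big(\tilde\chi_F-\operatorname{sign}(h(\xi)-h)\big)\,dh=2\Big(u_k(w)-\frac{h(\xi)}a\Big).$$
On this thin set, the truncated kernel times the Jacobian converges uniformly to $\frac12\mathcal K_\ell(w-w_0)$. So the outer part tends to
$$\int_{\|w\|<R}\big(u(w)-u^-(w_0)\big)\mathcal K_\ell(w-w_0)\,dw .$$
This differs from the integral in (4.6) by at most $C_{R_0}R^{-1-s}$, which proves (4.6).

Finally, $u^-$ can be touched from below, and $u^+$ from above, at some points of the unit ball. So $A_R$ is neither $+\infty$ nor $-\infty$. ∎

### 4.3. The limit is a polynomial

Define
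$$Lv(w)=\frac12\int\big(v(w+y)+v(w-y)-2v(w)\big)\mathcal K(y)\,dy .$$

**Lemma 4.4.** *We have $u^-=u^+=c_1z_2+c_2z_2^2+c_3z_3$ for some constants $c_i$.*

*Proof. Step 1. The equation.* Let
$$v_\varepsilon(w)=\inf_{\tilde w}\Big(U^-(\tilde w)+\frac{|\tilde w-w|^2}\varepsilon\Big).$$
These functions are uniformly bounded and semiconcave, and $v_\varepsilon\to U^-$ almost everywhere. Take $w$ in a compact subset of $\{\|w\|<R_0\}$, and $\varepsilon$ small. The infimum is attained at a point $w_\varepsilon$ with $|w_\varepsilon-w|\le C\sqrt\varepsilon$, and
$$U^-(w_\varepsilon+y)-u^-(w_\varepsilon)\ge v_\varepsilon(w+y)-v_\varepsilon(w)\qquad\text{for all }y .$$
By Alexandrov's theorem, $v_\varepsilon$ is twice differentiable at almost every $w$. At such a point, $u^-$ is touched from below at $w_\varepsilon$ by a quadratic polynomial. Put $D=U-U^-\ge0$ and let $\ell\to0$ in (4.6). For every $\ell'>0$ we obtain
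$$Lv_\varepsilon(w)+(D*\mathcal K_{\ell'})(w_\varepsilon)+A_R\le e(R).$$

Integrate against a test function $\psi\ge0$ supported in $\{\|w\|<R_0\}$. The second differences of $v_\varepsilon$ are bounded above by $C_\varepsilon\min(|y|^2,1)$, so Tonelli's theorem gives $\int\psi Lv_\varepsilon=\int v_\varepsilon L\psi$. Letting $\varepsilon\to0$,
$$\int U^-L\psi+\int D\,(\psi*\mathcal K_{\ell'})\le\big(e(R)-A_R\big)\int\psi .$$
As $\ell'\to0$, we have $\psi*\mathcal K_{\ell'}\to\infty$ wherever $\psi>0$. Hence $D=0$ almost everywhere on $\{\|w\|<R_0\}$.

Since $R_0$ is arbitrary, $u^-=u$ almost everywhere, and similarly $u^+=u$. The two inequalities now give $|LU+A_R|\le e(R)$ on $\{\|w\|<R_0\}$, in the sense of distributions.

*Step 2. A Liouville argument.* Test this inequality with $\partial_i\psi$, $i=2,3$, which removes the constant $A_R$. We have $|L\partial_i\psi|\le C(1+\|w\|)^{-5-s}$, with $C$ controlled by a Schwartz seminorm of $\psi$. By (4.5) and $\alpha<s$, we may let $R\to\infty$, and we find
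$$\int u\,L\partial_i\psi=0 .$$
By density this holds for all Schwartz functions $\psi$.

The symbol of $-L$ is $\int(1-\cos(\omega\cdot y))\mathcal K(y)\,dy$. It is positive for $\omega\neq0$. It is also smooth there, because $\mathcal K$ is homogeneous and smooth away from $0$. So the Fourier transform of $u$ is supported at the origin. Thus $u$ equals almost everywhere a polynomial $\pi$, of weighted degree at most $2$ by (4.5).

*Step 3. Equality everywhere.* Suppose $u^-(w_1)<\pi(w_1)$. For large $A$, the function $u^--\pi+A|w-w_1|^2$ has a local minimum at a point $w_0$ with $u^-(w_0)<\pi(w_0)$. The integral in (4.6) then equals $(\pi-u^-)(w_0)\int\mathcal K_\ell+O(1)$. This tends to $+\infty$ as $\ell\to0$, a contradiction. So $\pi\le u^-$, and likewise $u^+\le\pi$. Hence $u^-=u^+=\pi$, and $\pi(0)=0$ by (4.5). ∎

*End of the proof of Proposition 4.2.* By Lemma 4.4, $u_k^\pm\to\pi$ locally uniformly. Therefore $F$ agrees with $\{h-a\pi<0\}$ up to $o(a)$ in $B_{1/2}$. Also $|\pi|\le1$ on the unit ball, by (4.5). For large $k$, the polynomial
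$$P_{k+1}(z)=P(z)-\rho^{2+\alpha}\,\pi(z_2/\rho,z_3/\rho^2)$$
has both required properties. This is a contradiction. ∎

## 5. Entire minimizers in the Heisenberg group

In this section $K$ is a model kernel, and $F$ is an entire minimizer for $(K,0)$. We write $F_\tau=F+\tau e_3$, which is a left translate of $F$.

### 5.1. Contact deformations

A vector field is *contact* if its flow preserves $\mathcal D$. If $\vartheta$ is the contact form, every smooth function equals $\vartheta(X)$ for a unique contact field $X$ [Gei, §2.3]. So contact fields can be cut off. Right-invariant fields are contact, since they generate left translations.

Let $\psi_\theta$ be the flow of a compactly supported contact field, with Jacobian $J_\theta$. Set
$$N_\theta(p,q)=K\big(\psi_\theta(p)^{-1}\psi_\theta(q)\big)J_\theta(p)J_\theta(q),\qquad k_\theta(p,z)=N_\theta(p,pz).$$
Then $\operatorname{Per}_K(\psi_\theta E;\Omega)=\operatorname{Per}_{N_\theta}(E;\Omega)$ whenever $\Omega$ contains the support of the field.

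**Lemma 5.1.** *For $|\theta|\le1$, bounded $p$, $l\le2$ and $|a|\le1$, we have $|\partial_\theta^l\partial_p^ak_\theta(p,z)|\le C\|z\|^{-4-s}$.*

*Proof.* The smooth map $\Psi(z)=\psi_\theta(p)^{-1}\psi_\theta(pz)$ vanishes at $z=0$. Since $\psi_\theta$ is contact, so do $\partial_{z_1}\Psi_3$ and $\partial_{z_2}\Psi_3$. This holds for all $(\theta,p)$. So for $\|z\|\le1$, all derivatives in $(\theta,p)$ of $\Psi'$ are $O(\|z\|)$, and those of $\Psi_3$ are $O(\|z\|^2)$. The same argument for $\psi_{-\theta}$ shows that $\|\Psi(z)\|$ is comparable to $\|z\|$. The bound follows from the homogeneity of $K$.

For large $z$, we have $\Psi(z)=\psi_\theta(p)^{-1}p\,z$, and right-invariant derivatives of $K$ decay faster than $K$. The intermediate range is compact. ∎

**Lemma 5.2.** *For $g\in\mathbb H$ and $R\ge C\|g\|$,*
$$I\big((gF\setminus F)\cap B_R,\ (F\setminus gF)\cap B_R\big)\le C\Big(\frac{|g'|^2}{R^2}+\frac{g_3^2}{R^4}\Big)R^{4-s}.$$

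*Proof.* By scaling we may take $R=1$ and $\theta=|g|$ small. Cut off the right-invariant field with value $g/|g|$ at $0$, between $B_2$ and $B_3$. Then $F'=\psi_\theta F$ coincides with $gF$ in $B_1$, and with $F$ outside $B_3$. Write $\operatorname{Per}$ for $\operatorname{Per}_K(\cdot\,;B_4)$. Lemma 5.1 and (3.1) give
$$\operatorname{Per}(\psi_\theta F)+\operatorname{Per}(\psi_{-\theta}F)\le2\operatorname{Per}(F)+C\theta^2 .$$
By minimality, $\operatorname{Per}(F')\le\operatorname{Per}(F)+C\theta^2$. In the identity
$$\operatorname{Per}(F\cap F')+\operatorname{Per}(F\cup F')+4I(F'\setminus F,F\setminus F')=\operatorname{Per}(F)+\operatorname{Per}(F'),$$
each of the first two terms is at least $\operatorname{Per}(F)$. The claim follows. ∎

### 5.2. Half-spaces and graphs

We call $F$ a *graph set of sign $+$* if $F\subset F_\tau$ up to null sets for all $\tau>0$, and if for every $R$ there is $T$ such that
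$$\{|z'|\le R,\ z_3\le-T\}\subset\operatorname{int}F,\qquad\{|z'|\le R,\ z_3\ge T\}\subset\operatorname{ext}F.\tag{5.1}$$
The complement of such a set is a graph set of sign $-$.

**Proposition 5.3.** *Assume $0\in\partial F$. Then $F$ is a vertical half-space or a graph set. If $F$ is $\sigma$-flat at $(0,R_j)$ for a sequence $R_j\to\infty$, with $\sigma$ as in Theorem 4.1, then $F$ is a vertical half-space.*

*Proof. Step 1. Flatness at infinity.* In the second situation, Theorem 4.1 shows that $F$ agrees with some $\{\nu_j\cdot z'<0\}$ up to $C\|z\|^2/R_j$ in $B_{R_j}$, where $\frac12\le|\nu_j|\le2$. Let $j\to\infty$.

*Step 2. If $F$ contains a vertical half-space, then $F$ is one.* By Lemma 3.2, some sequence $\delta_{1/R_j}F$ with $R_j\to\infty$ converges to a minimizer $F_\infty$. We have $0\in\partial F_\infty$, and $F_\infty$ contains a half-space $\Pi=\{\nu\cdot z'<0\}$. Since $K$ is even, Lemma 3.3 gives
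$$0\ge\mathcal H_K[F_\infty](0)=2\int_{F_\infty\setminus\Pi}K .$$
So $F_\infty=\Pi$. By (U), Step 1 applies.

*Step 3. Monotonicity.* Apply Lemma 5.2 with $g=\tau e_3$ and let $R\to\infty$. The right-hand side is $C\tau^2R^{-s}$, so $F\subset F_\tau$ or $F_\tau\subset F$, up to null sets. The two corresponding sets of $\tau>0$ are closed and stable under addition. One of them accumulates at $0$, and hence equals $(0,\infty)$. Passing to the complement if necessary, we assume $F\subset F_\tau$ for all $\tau>0$.

*Step 4. Cylinders.* Let $S\times\mathbf R$ be an entire minimizer, and apply Lemma 5.2 with $g=(v,0)$. If $(S+v)\setminus S$ and $S\setminus(S+v)$ both had positive area, the left-hand side would be at least $cR^2$ for large $R$. The right-hand side is $O(R^{2-s})$, so this is impossible.

As in Step 3, $\chi_S$ is then monotone in every direction. The directions of increase and of decrease are two closed sets that cover the circle and are opposite to each other. So they meet, and $S$ is invariant in some direction. Hence $S$ is empty, a half-plane, or $\mathbf R^2$.

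*Step 5. Conclusion.* The monotone limits $F_{\pm\infty}$ of $F_\tau$ as $\tau\to\pm\infty$ are cylinders. They are minimizers by Lemma 3.2, and $F_{-\infty}\subset F\subset F_{+\infty}$. If one of them is a half-space, then so is $F$, by Step 2 applied to $F$ or $F^c$. Otherwise Step 4 gives $F_{-\infty}=\emptyset$ and $F_{+\infty}=\mathbb H$. Then (5.1) follows from (U), applied to the disc $\{|z'|\le R,\ z_3=0\}$, and from monotonicity. ∎

**Lemma 5.4.** *Let $\mathcal G$ be a family of entire minimizers for model kernels, with a common constant $\Lambda$, whose boundaries contain $0$. Assume that $\mathcal G$ is compact in $L^1_{\rm loc}$ and contains no vertical half-space. Then there is $C_1\ge1$ such that, for each $F\in\mathcal G$, one of $F$, $F^c$ satisfies (5.1) with $R=1$ and $T=C_1$.*

*Proof.* All members of $\mathcal G$ are graph sets. If one of them satisfies (5.1) with $R=1$, then by (U) all nearby members have the disc $\{|z'|\le1,\ z_3=-T\}$ in their interior, and the opposite disc in their exterior. By monotonicity they satisfy (5.1) with the same $T$. Conclude by compactness. ∎

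### 5.3. Graph sets have no vertical tangent plane

**Lemma 5.5.** *Let $F$ be a graph set of sign $+$ with $0\in\partial F$. Suppose that $F$ agrees with $\{P<0\}$ up to $C\|z\|^{2+\alpha}$ near $0$, where $P=\nu\cdot z'+Q(z')+\lambda z_3$ and $\nu\neq0$. Then $\lambda>0$.*

*Proof.* The set $F$ is as flat as we like at small scales around $0$. So Theorem 4.1 applies, at a common scale, at all points of $\partial F\cap B_\varepsilon$, for some $\varepsilon<1$. At these points $F$ has interior and exterior tangent paraboloids, with uniform constants.

Let $X$ be a contact field compactly supported in $B_\varepsilon$, with $X(0)=(\nu,0)$, and let $\psi_\theta$ be its flow. Take $0\le\theta\le1$ and $y\in\partial(\psi_\theta F)\cap\operatorname{supp}X$. By (1.1), $\psi_\theta F$ has paraboloids on both sides at $y$, again with uniform constants. It is a minimizer for $N_{-\theta}$, so $\mathcal H_{N_{-\theta}}[\psi_\theta F](y)=0$ by Lemma 3.3.

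Since $k_0=K$, Lemma 5.1 gives
$$|k_{-\theta}-K|+|\partial_pk_{-\theta}|\le C\theta\|z\|^{-4-s}.$$
By symmetry of the kernel, it follows that $|k^{\rm od}_{-\theta}|\le C\theta\|z\|^{-3-s}$ for $\|z\|\le1$. Near $z=0$, the even part of $\tilde\chi_{\psi_\theta F}(y\,\cdot)$ is supported between the two paraboloids. Therefore
$$\big|\mathcal H_K[\psi_\theta F](y)\big|\le C\theta .\tag{5.2}$$

Fix $\tau\in(0,1)$. Let $\theta^*\in[0,1]$ be the largest number such that $\psi_\theta(\overline F)\subset\overline{F_\tau}$ for all $\theta\in[0,\theta^*]$. If $\theta^*<1$, the boundaries of $\psi_{\theta^*}F$ and $F_\tau$ meet at some $y\in\operatorname{supp}X$, since otherwise $\theta^*$ could be increased. Then $F_\tau$ has an interior paraboloid at $y$, and Lemma 3.3 and (5.2) give
$$0\ge\mathcal H_K[F_\tau](y)\ge-C\theta^*+2\int_{F_\tau\setminus\psi_{\theta^*}F}K(y^{-1}q)\,dq .$$
Over the annulus $\{1<|z'|<2\}$ the flow is the identity, and $F$ is the subgraph of a bounded function. So the last integral is at least $c\tau$. In all cases we conclude that $\theta^*\ge c\tau$, with $c>0$ independent of $\tau$.

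Thus $\overline F$ contains the point $y_\tau=\psi_{c\tau}(0)-\tau e_3=(c\tau\nu,-\tau)+O(\tau^2)$, and
$$c\tau|\nu|^2-\lambda\tau+O(\tau^2)=P(y_\tau)\le C\|y_\tau\|^{2+\alpha}\le C\tau^{1+\gamma}.$$
Dividing by $\tau$ and letting $\tau\to0$ gives $\lambda\ge c|\nu|^2$. ∎

## 6. From flat points to all points

*Proof of Theorem 1.2.* By Proposition 2.3, we may assume that $E$ is a minimizer in $B_2\subset\mathbb H$ for an admissible pair. Take $\sigma$ from Theorem 4.1. For $p\in\partial E\cap\overline{B_1}$, let $r(p)$ be the largest $r\in(0,1]$ such that $E$ is $\sigma$-flat at $(p,r)$, and let $r(p)=0$ if there is none. The supremum is attained, because flatness is expressed by inclusions of open sets.

*Step 1. Scales above $r(p)$.* Let $\mathcal G$ be the set of all $L^1_{\rm loc}$ limits of sequences $E^{p_j,\rho_j}$, with $p_j\in\partial E\cap\overline{B_1}$ and $r(p_j)<\rho_j\to0$. By Lemma 3.2 and a diagonal argument, $\mathcal G$ is a compact family of entire minimizers. By (U), their boundaries contain $0$, and none is a half-space, since otherwise $E$ would be $\sigma$-flat at $(p_j,\rho_j)$.

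Let $C_1$ be given by Lemma 5.4. By compactness and (U), there is $r_1\in(0,1]$ such that, whenever $r(p)<\rho\le r_1$, there is a sign $\omega$ with
$$\{|z'|\le1,\ -4C_1\le\omega z_3\le-C_1\}\subset E^{p,\rho},\qquad\{|z'|\le1,\ C_1\le\omega z_3\le4C_1\}\subset(E^{p,\rho})^c.$$
For nearby values of $\rho$ these regions overlap on the vertical axis, so $\omega=\omega(p)$ does not depend on $\rho$. Choosing $\rho^2=|z_3|/(2C_1)$, we obtain
$$pz\in E\iff\omega z_3<0,\qquad\text{whenever }\ 2C_1\max(|z'|,r(p))^2<|z_3|\le2C_1r_1^2.\tag{6.1}$$

*Step 2. The scale $r(p)$.* We claim that there are $r_2\in(0,r_1/4)$ and $C_2$ with the following property. If $0<r=r(p)\le r_2$, then for some $b\in\mathbf R^2$ with $|b|\le C_2$,
$$E^{p,r}\text{ agrees with }\{\omega z_3-b\cdot z'<0\}\text{ up to }C_2|z'|^{1+\gamma}\text{ in }\{|z'|<1,\ |z_3|<4C_1\}.\tag{6.2}$$

Suppose that this fails, with $C_2=j$, at points $p_j$ with $r_j=r(p_j)\to0$. We may assume $\omega=+$. Along a subsequence, $E_j=E^{p_j,r_j}$ converges to a set $F$ with $\delta_{1/2}F\in\mathcal G$. This is a graph set, and its sign is $+$ by (6.1).

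Theorem 4.1 provides polynomials $P_j=\nu_j\cdot z'+Q_j+\lambda_jz_3$ for the sets $E_j$. Along a subsequence they converge to a polynomial that satisfies the hypothesis of Lemma 5.5 for $F$. Hence $\lambda_j\ge c>0$ for large $j$.

Put $b_j=-\nu_j/\lambda_j$ and $\tau=z_3-b_j\cdot z'$. The vectors $b_j$ are bounded, and in $B_1$ we have
$$P_j=\lambda_j\tau+O(|z'|^2),\qquad\|z\|^{2+\alpha}\le C\big(|z'|^{1+\gamma}+|\tau|^{1+\gamma}\big).$$
Near $0$ the term $|\tau|^{1+\gamma}$ is absorbed by $\lambda_j|\tau|$. So $E_j$ agrees with $\{\tau<0\}$ up to $C|z'|^{1+\gamma}$ in a fixed neighborhood of $0$, and the same holds for $F$ with $b=\lim b_j$.

Inside this neighborhood choose a closed cylinder $\{|z'|\le c_1,\ |z_3|\le c_2\}$, with $c_1$ much smaller than $c_2$. Its bottom lies in the interior of $F$ and its top in the exterior. By monotonicity and (U), for large $j$ the set $E_j$ contains $\{|z'|\le c_1,\ -4C_1\le z_3\le-c_2\}$ and misses its mirror image. This proves (6.2) over $\{|z'|\le c_1\}$, with a constant independent of $j$. Over $\{|z'|\ge c_1\}$, statement (6.2) is vacuous once $C_2$ is large. We have reached a contradiction.

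*Step 3. A tangent plane at every point.* Let $r=r(p)\le r_2$, and take $b=0$ if $r=0$. We claim that, for a large constant $C_3$,
$$p^{-1}E\text{ agrees with }\{\omega z_3-r\,b\cdot z'<0\}\text{ up to }C_3|z'|^{1+\gamma}\text{ in }\{|z'|<r_1,\ |z_3|<2C_1r_1^2\}.\tag{6.3}$$
Let $z$ lie in this cylinder, with $\omega z_3<r\,b\cdot z'-C_3|z'|^{1+\gamma}$.

- If $|z'|\ge r$, then $\omega z_3<-(C_3-C_2)|z'|^2\le-2C_1|z'|^2$, and $pz\in E$ by (6.1).
- If $|z'|<r$, Young's inequality gives $\omega z_3<2C_1r^2$. When $\omega z_3<-2C_1r^2$, we use (6.1). Otherwise we use (6.2), whose error after scaling back is $C_2r^{1-\gamma}|z'|^{1+\gamma}$. In both cases $pz\in E$.

The other inclusion is symmetric, and (6.3) follows.

If instead $r(p)>r_2$, we apply Theorem 4.1 at the scale $r(p)$. We use $\|z\|^{2+\alpha}\le C|z|^{1+\gamma}$, and we absorb $Q(z')$ into the error.

*Step 4. Conclusion.* The maps $q\mapsto p^{-1}q$ are affine, with bounded distortion. We have thus found $C$ and $r_3>0$ such that every $p\in\partial E\cap\overline{B_1}$ has a unit vector $n(p)\in\mathbf R^3$ for which
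$$E\text{ agrees with }\{n(p)\cdot(q-p)<0\}\text{ up to }C|q-p|^{1+\gamma}\text{ in }\{|q-p|<r_3\}.$$
Comparing this property at two points gives $|n(p)-n(\tilde p)|\le C|p-\tilde p|^\gamma$. So, near $p\in\partial E\cap B_1$, each line parallel to $n(p)$ meets $\partial E$ exactly once. The resulting graph is differentiable, with normal $n$, and hence of class $C^{1,\gamma}$. ∎

*Remark 6.1.* By (6.3) and Theorem 4.1, a boundary point is characteristic exactly when $r(p)=0$. At such a point, (6.1) shows that the surface deviates at most quadratically from the contact plane.

*Proof of Theorem 1.3.* In $\mathbb H$, the kernel $K_M$ is a model kernel. Suppose that $E$ is not a vertical half-space. By Proposition 5.3 we may assume that it is a graph set of sign $+$. By Theorem 1.2, $\partial E$ is a $C^{1,\gamma}$ surface.

No tangent plane of $\partial E$ contains $e_3$. At characteristic points this is clear, and at the others it follows from Remark 6.1, Theorem 4.1 and Lemma 5.5. By monotonicity and (5.1), each vertical line meets $\partial E$ in a nonempty compact interval, which must therefore be a point. So $\partial E$ is the graph of a function $u\in C^{1,\gamma}_{\rm loc}(\mathbf R^2)$.

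Finally, fix $p\in\partial E$. The closure of $\{E^{p,\rho}:\rho\ge1\}$ is compact by Lemma 3.2. It contains no half-space, by (U) and the second part of Proposition 5.3. Lemma 5.4 then shows that $|z_3|\le C_1\max(1,|z'|)^2$ on $p^{-1}\partial E$, which is the growth bound. ∎
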